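\documentclass[conference,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Pe}{P_{\mathbf e}}
\newcommand{\Px}{P_{\mathbf x}}
\newcommand{\Ex}{E_{\mathbf x}}
\newcommand{\tW}{\tilde W}
\newcommand{\umu}{\underline{\mu}}
\newcommand{\bmu}{\bar{\mu}}

\begin{document}
\title{Exact Error and Erasure Exponents for Block Codes with Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimal trade off between the error and erasure exponents of fixed length block codes with feedback is determined, at all rates, for binary input symmetric channels and for $q$-ary symmetric channels. As a special case, the reliability function of the binary symmetric channel with feedback is shown to equal the straight line bound. First an inner bound is derived for general discrete memoryless channels, using an encoder that follows a potential function. Then an outer bound is derived by running the sphere packing argument up to a stopping time. On general channels the two bounds meet at small erasure exponents. They also meet above the critical rate, under a condition that every binary input channel satisfies. An additive noise channel shows that the straight line bound is not always tight. Finally the erasure exponent of error free codes is determined for every channel whose zero error capacity is zero.
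\end{abstract}

\section{Introduction}
Noiseless feedback leaves the capacity of a discrete memoryless channel (DMC) unchanged \cite{sha}. Nor does it lift the error exponent of fixed length codes above the sphere packing exponent. Dobrushin \cite{dob} proved this for symmetric channels, and Nakibo\u{g}lu \cite{nak}, completing a sketch by Augustin \cite{aug}, proved it for all DMCs. Below the critical rate feedback does help, but the size of the gain has been unknown even for the binary symmetric channel (BSC).

Berlekamp \cite{ber} found the exponent of the BSC at zero rate; see also \cite{bur22}. Joining his value to the sphere packing curve by the straight line of Shannon, Gallager and Berlekamp \cite{SGB} gives an upper bound at all rates. In the other direction, Zigangirov \cite{zig} attained the sphere packing exponent on an interval that extends below the critical rate. His bound was improved at lower rates by Burnashev \cite{bur88}, and extended to other channels by D'yachkov \cite{dya} and by Nakibo\u{g}lu and Zheng \cite{NZ09}. As far as we know, the exponent of the BSC has remained open at the positive rates below that interval. Erasure channels are much simpler, because retransmission is optimal on them; see \cite{wil} for a recent exact treatment.

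Allowing the decoder to erase, as Forney \cite{for} did without feedback, turns the error exponent into a function $\E(R,\Ex)$ of the rate and the erasure exponent. Its value at $\Ex=0$ follows from the work of Burnashev \cite{bur76} and of Yamamoto and Itoh \cite{ito}. The closest earlier work on $\Ex>0$ is by Nakibo\u{g}lu and Zheng \cite{NZ}. They obtained an inner bound from a code with two phases of fixed lengths, and an outer bound from a straight line argument. They also bounded the erasure exponent of codes that never make an undetected error. Their bounds leave a gap for the BSC even above the critical rate. Lalitha and Javidi \cite{LJ} later used these bounds to study almost fixed length codes.

We close this gap, at all rates, for a class of channels that contains the binary input symmetric channels and the $q$-ary symmetric channels. For the BSC with crossover probability $p$, let $E_0$ be Gallager's function, let $\mu(s)=-\ln\left(p^s(1-p)^{1-s}+p^{1-s}(1-p)^s\right)$, and let $\rho_s$ solve $E_0(\rho_s)=\mu(s)$. We prove that the exponents without and with erasures are
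\begin{equation}\label{eq:bsc}
\E(R)=\max_{0\le\rho\le\rho_{1/3}}[E_0(\rho)-\rho R],\qquad
\E(R,\Ex)=\Ex+\max_{0<s\le 1/3}\frac{\mu(s)-\rho_sR-\Ex}{s}
\end{equation}
for $0<R<C$ and $0<\Ex\le\E(R)$.

Our encoder partitions the messages according to their likelihoods, as those of \cite{zig,dya,NZ09} do. The new ingredient is the potential function that guides the partition. It treats the few likely messages individually and the many unlikely ones as in random coding, and the passage between the two treatments costs nothing in the exponent. Smoothing a maximum with a regularizer is a standard device in online learning \cite{CL}. The converse combines the splitting argument of \cite{SGB,NZ}, Augustin's averaging over subblocks, and a stopping rule in the spirit of Blackwell's approachability theorem \cite{bla}.

Section \ref{sec:model} fixes the notation. Sections \ref{sec:inner} and \ref{sec:outer} derive the inner and outer bounds for general DMCs. Section \ref{sec:exact} identifies where they meet, and shows that the resulting formula cannot hold for all channels. Section \ref{sec:free} treats error free codes, and Section \ref{sec:disc} states what remains open.

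\section{Model and Notation}\label{sec:model}
The channel $W$ has finite alphabets $\X$ and $\Y$ and capacity $C>0$. Its smallest nonzero entry is $e^{-\Delta_0}$. We assume that any two inputs share an output, i.e.\ that the zero error capacity is zero.\footnote{Otherwise error free codes attain the erasure exponent $E_{sp}(R)$ by \cite[Theorem 4]{NZ}, and the sphere packing bound \cite{nak} leaves no trade off to determine.}

A code of length $n$ has $M$ equally likely messages. Each input is a function of the message, the earlier outputs, and randomness shared by the terminals. The decoder names a wrong message with probability $\Pe$ and erases with probability $\Px$. Rates and exponents of sequences of codes are lower limits, as in \cite{NZ}, and $R>0$ throughout. The best error exponent of erasure free codes of rate at least $R$ is $\E(R)$. The best error exponent of codes with rate at least $R$ and erasure exponent at least $\Ex$ is $\E(R,\Ex)$.

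It is convenient to merge the two probabilities into one risk. For $T\ge0$ put $\tau=e^{nT}$, and let $J_\tau(M,t)$ be the minimum of $\Px+\tau\Pe$ over codes of length $t$ with $M$ messages. A deterministic code attains this minimum. Let $F(R,T)$ be the supremum of $\liminf -\frac1n\ln(\Px+\tau\Pe)$ over sequences of rate at least $R$. A diagonal argument shows that the supremum is attained. Hence
\begin{equation}\label{eq:EF}
\E(R)=F(R,0),\qquad \E(R,\Ex)=\Ex+\sup\{T\ge0:F(R,T)\ge\Ex\}\quad\text{for }0<\Ex\le\E(R).
\end{equation}
For larger $\Ex$ one has $\E(R,\Ex)=\E(R)$ \cite[Section II]{NZ}. So it suffices to find $F$.

For $\rho\ge0$ we always write $\sigma=1/(1+\rho)$. Let
\begin{align*}
W_P(y)&=\Big(\sum\nolimits_xP(x)W(y|x)^\sigma\Big)^{1/\sigma},& E_0(\rho)&=\max_P\,-\ln\sum\nolimits_yW_P(y),\\
\mu_{xx'}(s)&=-\ln\sum\nolimits_yW(y|x)^{1-s}W(y|x')^s,& \mu(s)&=\max_{x,x'}\mu_{xx'}(s),\qquad 0<s<1.
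\end{align*}
The function $E_0$ is continuous and nondecreasing, has slope $C$ at zero, and satisfies $E_0(\rho)\le\rho C$. The exponents $E_r(R)$ and $E_{sp}(R)$ are the suprema of $E_0(\rho)-\rho R$ over $0\le\rho\le1$ and over $\rho\ge0$, respectively. Each $\mu_{xx'}$ is concave and bounded, and $\mu(s)=\mu(1-s)$. Let $\bmu$ be the least concave majorant of $\mu$, and for $s\le\frac12$ let $\umu(s)$ be the minimum of $\mu$ on $[s,\frac12]$. Both of our bounds have the form
\begin{equation}\label{eq:FA}
F_A(R,T)=\sup_{\rho\ge0,\ 0<s\le1/2}\big[\min\{E_0(\rho),\bmu(s),A\}-\rho R-sT\big].
\end{equation}

\begin{definition}
A channel is \emph{equidistant} if $\mu_{xx'}$ is the same function for all ordered pairs of distinct inputs.
\end{definition}
Binary input symmetric channels with any output alphabet are equidistant. So are the $q$-ary symmetric channels, with or without an erasure output.

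The entries of a vector $w$ in decreasing order are $w_{(1)}\ge w_{(2)}\ge\cdots$. Constants implied by $O(\cdot)$ do not depend on $n$, on $M$ or on the code. Every exchange of a minimum and a supremum below is justified by Sion's theorem \cite{sio}: the function is convex and continuous in a variable from a compact convex set, and concave and continuous in a variable from a convex set.

\section{An Inner Bound for the Trade Off}\label{sec:inner}
Fix $\rho>0$, $s\in(0,\frac12]$ and $\Delta>0$. To avoid logarithms of zero, the terminals compute with the matrix $\tW=\max\{W,e^{-\Delta}\}$, which need not be stochastic. Each message $m$ carries a weight $w_m$, initially $1/M$. When $m$ is assigned the input $x_m$ and $y$ is received, $w_m$ is multiplied by $\tW(y|x_m)$. Thus $w_m(y^t)$ is at least the joint probability of $m$ and $y^t$.

A \emph{profile} is a probability vector $\xi=(\xi_0;\xi_1,\dots,\xi_k)$ with $k\ge0$ and $0<\xi_i\le1-s$ for $i\ge1$. It describes $k$ heavy messages together with many light ones of total mass $\xi_0$. Define
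\begin{equation}\label{eq:Z}
Z(\xi)=\min_{P,x_1,\dots,x_k}\sum_y\tW_P(y)^{\xi_0}\prod_{i=1}^k\tW(y|x_i)^{\xi_i},\qquad
\Lambda_\Delta(\rho,s)=-\ln\sup_\xi Z(\xi).
\end{equation}
The quantity $\Lambda_\Delta$ is nondecreasing in $\Delta$. We denote its limit by $\Lambda(\rho,s)$.

\subsection{Coding Algorithm}\label{sec:alg}
Let $\Theta$ be the set of probability vectors on the messages whose entries are at most $1-s$. With $H$ denoting entropy and $\gamma=n^{2/3}$, define the potential $\Phi$ by
\begin{equation}\label{eq:Phi}
\ln\Phi(w)=\max_{\theta\in\Theta}\Big\{\sum\nolimits_m\theta_m\ln w_m+(1+\rho)H(\theta)-\gamma\|\theta\|_2^2\Big\}.
\end{equation}
The maximizer is unique. Its entries are positive, because entropy has infinite slope at zero.

Before each channel use the terminals compute the maximizer $\theta$. A message is \emph{heavy} if $\theta_m>\delta=n^{-1/3}$, and \emph{light} otherwise. The heavy entries and the total light mass $\xi_0$ form a profile $\xi$. Take $P,x_1,\dots,x_k$ attaining $Z(\xi)$ and give the heavy messages the inputs $x_1,\dots,x_k$. Place the light messages one at a time, each on an input $x$ whose light mass is still below $\xi_0P(x)$. In the end, input $x$ carries light mass at most $\xi_0P(x)+\delta$.

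The quadratic term in (\ref{eq:Phi}) keeps the heavy entries almost constant during one channel use. It has little effect on the light entries, and it changes $\Phi$ by a subexponential factor only.

\subsection{Decoding Rule}
Call a message of largest weight the \emph{leader}, and put
\[
a=w_{(1)},\qquad b=\Big(\sum\nolimits_{i\ge2}w_{(i)}^\sigma\Big)^{1/\sigma},\qquad \varphi_s(w)=\max\{a,b\}^{1-s}\,b^s .
\]
At time $n$ the decoder names the leader if $a>\tau b$, and erases otherwise. Since $\sum_{i\ge2}w_{(i)}\le b$, the output sequence contributes at most $\tau b$ to the risk in the first case and at most $a+b$ in the second. In both cases
\begin{equation}\label{eq:term}
\text{the contribution of $y^n$ to }\Px+\tau\Pe\text{ is at most }2\tau^s\varphi_s(w(y^n)).
\end{equation}
The rule does not depend on $s$, so (\ref{eq:term}) holds for every $s$.

\subsection{Error Analysis}
\begin{lemma}\label{lem:pot}
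Run the algorithm for $t\le n$ channel uses from any positive weights $w$. Then
\[
\sum\nolimits_{y^t}\varphi_s(w(y^t))\le\varphi_s(w)\,e^{-t\Lambda_\Delta(\rho,s)+O(n^{2/3})}.
\]
\end{lemma}
\begin{proof}
We use the variational identity
\begin{equation}\label{eq:gibbs}
\max_\pi\Big\{\sum\nolimits_m\pi_m\ln v_m+(1+\rho)H(\pi)\Big\}=(1+\rho)\ln\sum\nolimits_mv_m^\sigma,
\end{equation}
where the maximum is attained at $\pi_m\propto v_m^\sigma$. We first show that
\begin{equation}\label{eq:cmp}
e^{-\gamma}\varphi_s(w)\le\Phi(w)\le2^{1+\rho}\varphi_s(w).
\end{equation}
If $\theta$ gives mass $u\le1-s$ to the leader, then by (\ref{eq:gibbs}) the objective in (\ref{eq:Phi}) is at most $u\ln a+(1-u)\ln b+(1+\rho)\ln2$. This gives the upper bound. For the lower bound when $a\ge b$, give mass $1-s$ to the leader and spread the rest in proportion to $w_m^\sigma$. When $a<b$, take $\theta_m\propto w_m^\sigma$ for all $m$; this lies in $\Theta$ because its largest entry is below $\frac12$.

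Now consider one channel use with output $y$. Let $d_m=\ln\tW(y|x_m)$ and let $w'$ be the new weights. By the first order optimality of $\theta$ on the convex set $\Theta$, the objective in (\ref{eq:Phi}) at any $\theta'\in\Theta$ is at most $\ln\Phi(w)-(1+\rho)D(\theta'\|\theta)-\gamma\|\theta'-\theta\|_2^2$. Therefore
\[
\ln\frac{\Phi(w')}{\Phi(w)}\le\max_{\theta'}\Big\{\langle\theta',d\rangle-(1+\rho)D(\theta'\|\theta)-\gamma\|\theta'-\theta\|_2^2\Big\}.
\]
For any vector $\beta$ we have $-\gamma\|\theta'-\theta\|_2^2\le\langle\beta,\theta'-\theta\rangle+\|\beta\|_2^2/(4\gamma)$. Using this and (\ref{eq:gibbs}),
\begin{equation}\label{eq:step}
\ln\frac{\Phi(w')}{\Phi(w)}\le(1+\rho)\ln\sum_m\theta_me^{\sigma(d_m+\beta_m)}-\langle\beta,\theta\rangle+\frac{\|\beta\|_2^2}{4\gamma}.
\end{equation}
Put $\bar d=\ln\tW_P(y)$. Choose $\beta_m=\bar d-d_m$ for heavy messages and $\beta_m=0$ for light ones. Both $\bar d$ and $d_m$ lie in $[-\Delta,0]$ and at most $1/\delta$ messages are heavy, so $\|\beta\|_2^2\le\Delta^2/\delta$. The placement of the light messages gives
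\[
\sum_m\theta_me^{\sigma(d_m+\beta_m)}\le(1-\xi_0)e^{\sigma\bar d}+\xi_0e^{\sigma\bar d}+\delta|\X|\le e^{\sigma\bar d}\big(1+\delta|\X|e^{\Delta}\big).
\]
Hence the right side of (\ref{eq:step}) is at most
\[
\xi_0\bar d+\sum_{m\text{ heavy}}\theta_md_m+(1+\rho)\delta|\X|e^\Delta+\frac{\Delta^2}{4\gamma\delta}.
\]
The last two terms are $O(n^{-1/3})$. Exponentiating and summing over $y$ gives $\sum_y\Phi(w')\le\Phi(w)Z(\xi)e^{O(n^{-1/3})}$. Iterating this inequality and applying (\ref{eq:cmp}) proves the lemma.
\end{proof}

Initially $\varphi_s(w)\le M^\rho$. Lemma \ref{lem:pot} and (\ref{eq:term}) therefore give the following coding theorem.

\begin{theorem}\label{thm:ach}
For every DMC, $\rho>0$, $s\in(0,\frac12]$, $\Delta>0$ and $M\ge2$,
\[
J_\tau(M,n)\le\tau^sM^\rho e^{-n\Lambda_\Delta(\rho,s)+O(n^{2/3})}.
\]
Consequently $F(R,T)\ge\Lambda(\rho,s)-\rho R-sT$.
\end{theorem}

\subsection{Lower Bound to $F(R,T)$}
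We now bound $\Lambda$ in terms of $E_0$ and $\mu$.

\begin{lemma}\label{lem:eval}
$\Lambda(\rho,s)\ge\min\{E_0(\rho),\lambda\}$, where
\begin{enumerate}
\item[(a)] $\lambda=\umu(\min\{s,\sigma\})$ for every channel;
\item[(b)] $\lambda=\umu(\min\{s,\frac13\})$ if $|\X|=2$;
\item[(c)] $\lambda=\mu(s)$ if the channel is equidistant and $|\X|\ge3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P^*$ attain $E_0(\rho)$. We bound $Z(\xi)$ by the sums that define $E_0$ and $\mu_{xx'}$, with $\tW$ in place of $W$. As $\Delta\to\infty$ these sums converge to those for $W$, uniformly over the compact range of orders that we use. So we drop the tilde. Three assignments are available.
\begin{enumerate}
\item[(i)] Suppose some of the entries $\xi_0,\dots,\xi_k$ add up to $u\in(0,1)$. Send them to one input and the remaining entries to another, with $P$ a point mass. This gives $Z\le e^{-\mu(u)}$.
\item[(ii)] Suppose $\xi_i\le\sigma$ for all $i\ge1$. Take $P=P^*$ and draw the $x_i$ independently from $P^*$. By Jensen's inequality the mean of $W(y|x_i)^{\xi_i}$ is at most $W_{P^*}(y)^{\xi_i}$. So $Z\le e^{-E_0(\rho)}$.
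\item[(iii)] Suppose $u=1-\xi_0\le P^*(x)$ for some $x$. Put all heavy entries on $x$, and choose $P$ so that the total input distribution is $P^*$. The arithmetic-geometric mean inequality, applied to the $\sigma$th powers, gives $W(y|x)^uW_P(y)^{1-u}\le W_{P^*}(y)$. So $Z\le e^{-E_0(\rho)}$.
\end{enumerate}

(a) Either (ii) applies, or some heavy entry lies in $(\sigma,1-s]$ and (i) applies to it.

(b) If $\xi_0\ge\frac12$ then (iii) applies. Otherwise put $s'=\min\{s,\frac13\}$, so that all entries are at most $1-s'$. If one of them is at least $s'$, apply (i) to it. If not, add entries until their total first reaches $s'$. This total is below $2s'\le1-s'$, and (i) applies to it.

(c) First let $\xi_0\le1-s$. Merge the two smallest entries repeatedly until at most three groups remain. Each merged group has mass at most $\frac12$. Send the groups to distinct inputs. The sum in (\ref{eq:Z}) is a convex function of the three masses. These range over a polytope whose vertices are the permutations of $(1-s,s,0)$. Hence $Z\le e^{-\mu(s)}$.

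Now let $u=1-\xi_0<s$, and fix $x$ with $P^*(x)>0$. By (ii) and (iii) we may assume $u>\sigma$ and $u>P^*(x)$. Put the heavy entries on $x$, and let $P$ be $P^*$ conditioned on avoiding $x$. The function $v\mapsto\sum_yW(y|x)^vW_P(y)^{1-v}$ is convex. At $v=P^*(x)$ it is at most $e^{-E_0(\rho)}$, as in (iii). At $v=s$ it is at most $e^{-\mu(s)}$, because $\sigma\le1-s$ implies $W_P(y)^{1-s}\le\sum_{x'}P(x')W(y|x')^{1-s}$. Since $u$ lies between these two points, the claim follows.
\end{proof}

The next lemma lets us pass from $\mu$ to $\bmu$. It is needed only when $\mu$ is not concave.

\begin{lemma}\label{lem:chord}
Let $0<s_1<s_2\le\frac12$ and $\lambda_1<\lambda<\lambda_2$. Suppose $\Lambda(\rho,s_1)\ge\lambda_1$, $\Lambda(\rho,s_2)\ge\lambda$ and $\mu(s_2)\ge\lambda_2$. If $(s,\lambda)$ lies on the segment from $(s_1,\lambda_1)$ to $(s_2,\lambda_2)$, then $F(R,T)\ge\lambda-\rho R-sT$.
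\end{lemma}
\begin{proof}
After lowering the three levels by the same small amount, we may assume that the hypotheses hold for $\tW$ with some finite $\Delta$. Let $c$ be the slope of the segment. If $T\ge c$ then $\lambda-sT\le\lambda_1-s_1T$, and Theorem \ref{thm:ach} suffices. So let $T<c$.

When $t$ channel uses remain, put $\Psi_i=\tau^{s_i}\varphi_{s_i}(w)e^{-t\lambda_i}$ and $z=\max\{0,\ln(a/b)\}$. Then
\begin{equation}\label{eq:psi}
\ln(\Psi_1/\Psi_2)=(s_2-s_1)(z-nT+ct).
\end{equation}
The code has three stages.

First run the algorithm with parameter $s_2$ until $t_0=\lfloor nT/c\rfloor$ uses remain. By Lemma \ref{lem:pot}, the sum of $\Psi_2$ over the outputs so far is at most $\tau^{s_2}M^\rho e^{-(n-t_0)\lambda-t_0\lambda_2+O(n^{2/3})}$.

Next, as long as $t>0$ and $z>nT-ct+\Delta$, send $x$ for the leader and $x'$ for all other messages, where $(x,x')$ attains $\mu(s_2)$. Here $z>\Delta$, so the leader does not change and $\varphi_{s_2}=a^{1-s_2}b^{s_2}$ both before and after the channel use. Hence the sum of $\Psi_2$ does not increase.

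If this stage ends with $t=0$, the contribution to the risk is at most $2\Psi_2$ by (\ref{eq:term}). Otherwise $\Psi_1\le e^\Delta\Psi_2$ by (\ref{eq:psi}). We then finish with the algorithm for $s_1$, which contributes at most $\Psi_1e^{O(n^{2/3})}$.

The exponent of the total risk is thus at least $\lambda+(\lambda_2-\lambda)T/c-s_2T-\rho R=\lambda-\rho R-sT$.
\end{proof}

Call $A>0$ \emph{admissible} if $\min\{\mu,A\}$ is nondecreasing on $(0,\frac12]$ and one of the following holds:
\begin{enumerate}
\item[(a)] $A\le E_0(1)$;
\item[(b)] $|\X|=2$ and $A\le\mu(\frac13)$;
\item[(c)] the channel is equidistant and $|\X|\ge3$.
\end{enumerate}
Let $d$ be the least positive value of $\mu_{xx'}(\frac12)$. By the concavity of the $\mu_{xx'}$, the monotonicity requirement holds whenever $A\le d$. It holds for every $A$ if each $\mu_{xx'}$ is largest at $\frac12$. Such channels are called pairwise reversible \cite{SGB}, and they include the equidistant ones.

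\begin{theorem}\label{thm:inner}
$F(R,T)\ge F_A(R,T)$ for every admissible $A$.
\end{theorem}
\begin{proof}
Since $F\ge0$, it suffices to fix $\rho$, $s$ and $0<\lambda<\min\{E_0(\rho),\bmu(s),A\}$ and prove $F\ge\lambda-\rho R-sT$. In case (a) replace $\rho$ by $\min\{\rho,1\}$, so that $\sigma\ge\frac12$. In each case Lemma \ref{lem:eval} gives $\Lambda(\rho,s')\ge\min\{\lambda,\mu(s')\}$ for all $s'\le\frac12$.

Because $\bmu(s)>\lambda$, some weighted average of $\mu$ at two points $s_1\le s_2$ exceeds $\lambda$, while the same average of the points is at most $s$. By the symmetry of $\mu$ we may take $s_2\le\frac12$. If $\mu(s_1)\ge\lambda$, apply Theorem \ref{thm:ach} with $s_1\le s$. Otherwise apply Lemma \ref{lem:chord} with $\lambda_i=\mu(s_i)$; the segment reaches the level $\lambda$ at a point no larger than $s$.
\end{proof}

\section{An Outer Bound for the Trade Off}\label{sec:outer}
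In this section codes are deterministic, $W(y^t|m)$ is the probability of $y^t$ given the message $m$, and $w_m(y^t)=W(y^t|m)/M$. We first reduce to codes with few messages, then bound their risk, and finally account for the rate.

\subsection{Splitting a Code}
The following is a version of \cite[Theorem 1]{SGB} and \cite[Theorem 2]{NZ} for a single code.

\begin{lemma}\label{lem:split}
For a code of length $n'$ with $M\ge K\ge2$ messages and any $t\le n'$,
\[
\Px+\tau\Pe\ge J_\tau(K,n'-t)\sum_{y^t}\sum_{i\ge K}w_{(i)}(y^t).
\]
\end{lemma}
\begin{proof}
Fix $y^t$. The rest of the code is a code of length $n'-t$, so the conditional risks of any $K$ messages add up to at least $KJ_\tau(K,n'-t)$. Sort the messages by weight and cut the list into consecutive groups of $K$. The contribution of $y^t$ is at least $KJ_\tau(K,n'-t)\sum_{1\le j\le M/K}w_{(jK)}$. Finally $K\sum_jw_{(jK)}\ge\sum_{i\ge K}w_{(i)}$.
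\end{proof}

\subsection{Codes with Few Messages}
Feedback does not improve the trade off between the two error exponents of a two message code. This is attributed to Shannon and Gallager in \cite{ber} and proved in \cite[Lemma 3]{NZ}. We need the following form, which is proved in the Appendix.

\begin{lemma}\label{lem:two}
For any feedback encoder with two messages and any $v_1,v_2>0$,
\[
\sum_{y^t}\min\{v_1W(y^t|1),v_2W(y^t|2)\}\ge e^{-O(\sqrt t)}\inf_{0<s<1}v_1^{1-s}v_2^se^{-t\mu(s)},
\]
where the implied constant depends only on $W$.
\end{lemma}

For a probability vector $\xi=(\xi_1,\dots,\xi_K)$ with positive entries, let
\[
h(\xi)=\max_{x_1,\dots,x_K}-\ln\sum_y\prod_iW(y|x_i)^{\xi_i},\qquad
B=\inf_{K,\ \xi:\ \xi_{(1)}\le1/2}\max\{h(\xi),\bmu(\xi_{(1)})\}.
\]
The vector $(\frac12,\frac12)$ shows that $B$ is finite. If $|\X|=2$ then $h(\frac13,\frac13,\frac13)=\mu(\frac13)$, so $B\le\bmu(\frac13)$. For the BSC the next lemma recovers Berlekamp's converse \cite{ber}.

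\begin{lemma}\label{lem:few}
For every $\lambda>B$ there is a $K$ such that every feedback encoder with $K$ messages satisfies $\sum_{y^t}w_{(2)}(y^t)\ge e^{-t\lambda-O(1+\sqrt t)}$.
\end{lemma}
\begin{proof}
Take $\xi$ with $s_0=\xi_{(1)}\le\frac12$, $h(\xi)\le\lambda$ and $\bmu(s_0)\le\lambda$. If $K=2$ then $\bmu(s_0)=\sup\mu$, and Lemma \ref{lem:two} gives the claim. Let $K\ge3$. Since $\bmu$ is concave and symmetric, there is a $c\ge0$ with $\mu(s)\le\lambda+c(s-s_0)$ for all $s$.

Consider only output paths along which all likelihoods are positive. Let $u_m$ be the current log likelihood of message $m$, and let $z=u_{(1)}+u_{(2)}-2u_{(3)}\ge0$. Stop as soon as $z\ge ct'$, where $t'$ is the number of remaining channel uses. This happens at the latest when $t'=0$. One channel use increases $z$ by at most $2\Delta_0$, so at the stop $z\le ct'+O(1)$. Therefore
\begin{equation}\label{eq:lin}
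\sum\nolimits_m\xi_mu_m\le u_{(3)}+s_0z\le u_{(3)}+s_0ct'+O(1).
\end{equation}
For $s\in(0,1)$ and $s'=\min\{s,1-s\}$, at the stop,
\[
(1-s)u_{(1)}+su_{(2)}-t'\mu(s)\ge u_{(3)}+s'ct'-t'\big(\lambda+c(s'-s_0)\big)=u_{(3)}+s_0ct'-t'\lambda .
\]
Apply Lemma \ref{lem:two} to the two messages that are most likely at the stop, and use (\ref{eq:lin}). The continuations of a stopped path then contribute at least $\exp\big(\sum_m\xi_mu_m-t'\lambda-O(1+\sqrt t)\big)$ to $\sum_{y^t} w_{(2)}$.

Because $h(\xi)\le\lambda$, the sum of $\exp\big(\sum_m\xi_mu_m+(t-t')\lambda\big)$ over paths does not decrease when a path is extended by one channel use. Its sum over the stopped paths is thus at least one. The lemma follows.
\end{proof}

\subsection{Sphere Packing up to a Stopping Time}
The straight line argument splits the block at a time fixed in advance, and so it replaces $E_0$ by its concave majorant. Letting the time depend on the code avoids this loss. The subblocks and the mixture $Q$ in the following proof are Augustin's ideas \cite{aug,nak}.

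\begin{lemma}\label{lem:sp}
Let $\nu$ be bounded, nonnegative and concave on $(0,\frac12]$, and put $f(\alpha)=\sup_s[\alpha\nu(s)-sT]$. Suppose that for some $K$ we have $J_\tau(K,t)\ge e^{-nf(t/n)-O(\sqrt n)}$ for all $0\le t\le n$. Then
\[
F(R,T)\le U(R):=\sup_{\rho\ge0,\ 0<s\le1/2}\big[\min\{E_0(\rho),\nu(s)\}-\rho R-sT\big].
\]
\end{lemma}
\begin{proof}
The function $U$ is finite, nonnegative and convex on $(0,\infty)$, and hence continuous. So it suffices to prove $F(R,T)\le U':=U(r)+(1+r)\epsilon$ for $0<r<R$ and $\epsilon>0$.

\emph{A reference measure.} For each $\rho>0$ there is a distribution $Q_\rho$ on $\Y$ with
\begin{equation}\label{eq:center}
\sum\nolimits_yW(y|x)^\sigma Q_\rho(y)^{1-\sigma}\ge e^{-\sigma E_0(\rho)}\qquad\text{for all }x.
\end{equation}
This is the optimality condition of \cite[Theorem 5.6.5]{gal}, with $Q_\rho\propto W_{P^*}$. Choose $N$ with $N\epsilon r>\sup\nu$. For a subblock length $\ell$, let $Q$ be the equal mixture of the uniform distribution on $\Y^\ell$ and the products $Q_\rho^{\otimes\ell}$ for $\rho\in\{\epsilon,2\epsilon,\dots,N\epsilon\}$.

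There are finitely many rules $g$ for choosing the $\ell$ inputs of a subblock from its earlier outputs. Let $W_g$ be the output distribution of the rule $g$, and put
\[
e_g(\rho)=\frac1\ell\min_V\big[D(V\|W_g)+\rho D(V\|Q)\big]=-\frac{1+\rho}{\ell}\ln\sum_{y^\ell}W_g(y^\ell)^\sigma Q(y^\ell)^{1-\sigma}.
\]
This function is concave and nondecreasing. Applying (\ref{eq:center}) letter by letter gives $e_g(\rho)\le E_0(\rho)+\rho\ln(N+1)/\ell$ at the grid points. Fix $\ell$ so large that the last term is at most $\epsilon$. Rounding $\rho$ up to the grid shows that
\[
\min\{e_g(\rho),\nu(s)\}-\rho r-sT\le U'
\]
for $\rho\le N\epsilon$. For larger $\rho$ the left side is negative, so the inequality still holds.

\emph{A tilted channel for each rule.} Write the minimum above as $\min_{\alpha\in[0,1]}[\alpha e_g(\rho)+(1-\alpha)\nu(s)]$. By the minimax theorem there is an $\alpha_g\in[0,1]$ with $\sup_\rho[\alpha_ge_g(\rho)-\rho r]+f(1-\alpha_g)\le U'$. Exchanging the supremum over $\rho$ with the minimum over $V$ gives a $V_g$ with
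\begin{equation}\label{eq:Vg}
\frac{\alpha_g}{\ell}D(V_g\|Q)\le r,\qquad\frac{\alpha_g}{\ell}D(V_g\|W_g)+f(1-\alpha_g)\le U'.
\end{equation}
If some $\alpha_g$ is zero then $f(1)\le U'$, and Lemma \ref{lem:split} with $t=0$ finishes the proof. So assume that all $\alpha_g$ are positive.

\emph{The stopping time.} Take a code with $M\ge e^{n(R+r)/2}$. Given the message and the past outputs, it uses some rule $g_j$ in the $j$th subblock. Define an auxiliary law $V$ under which the message is uniform and the $j$th subblock of outputs is drawn from $V_{g_j}$. Charge $\kappa_j=\ell/(n\alpha_{g_j})\ge\ell/n$ for this subblock. Stop just before the total charge would exceed one, or when no complete subblock is left.

At the stopping time $t$ we have $1-O(1/n)\le\sum_j\kappa_j\le1$ and $t/n=\sum_j\kappa_j\alpha_{g_j}$. By (\ref{eq:Vg}) and the convexity of $f$,
\[
\sum\nolimits_jD(V_{g_j}\|Q)\le nr,\qquad\sum\nolimits_jD(V_{g_j}\|W_{g_j})\le nU'-nf(1-t/n)+O(1).
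\]
The corresponding log likelihood ratios differ from these sums by stopped martingales with bounded increments. By Chebyshev's inequality, both differences are $O(\sqrt n)$ with auxiliary probability at least $\frac12$. Hence for some nonrandom $t$ there is a set of pairs $(m,y^t)$, of auxiliary probability at least $1/(2n+2)$, on which
\[
V(y^t|m)\le Q^{\otimes t/\ell}(y^t)\,e^{nr+O(\sqrt n)},\qquad W(y^t|m)\ge V(y^t|m)\,e^{-nU'+nf(1-t/n)-O(\sqrt n)}.
\]
Remove the pairs in which $m$ is among the $K-1$ most likely messages given $y^t$. By the first inequality they have auxiliary probability at most $Ke^{nr+O(\sqrt n)}/M$, which is exponentially small. The second inequality, summed over the remaining pairs, gives
\[
\sum_{y^t}\sum_{i\ge K}w_{(i)}(y^t)\ge e^{-nU'+nf(1-t/n)-O(\sqrt n)}.
\]
Lemma \ref{lem:split} and the hypothesis on $J_\tau(K,n-t)$ now give $\Px+\tau\Pe\ge e^{-nU'-O(\sqrt n)}$.
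\end{proof}

\begin{theorem}\label{thm:outer}
For every DMC, $F(R,T)\le F_B(R,T)\le F_\infty(R,T)$.
\end{theorem}
\begin{proof}
Fix $\lambda>B$ and take $K$ from Lemma \ref{lem:few}. With two messages, each of the three possible decisions costs at least $\min\{w_1,\tau w_2\}$. So Lemma \ref{lem:two} and the symmetry of $\mu$ give
\[
-\ln J_\tau(2,t')\le\sup_{0<s\le1/2}[t'\bmu(s)-snT]+O(\sqrt n).
\]
By Lemmas \ref{lem:split} and \ref{lem:few}, for $t'\le t\le n$,
\[
-\ln J_\tau(K,t)\le\sup_{0<s\le1/2}[(t-t')\lambda+t'\bmu(s)-snT]+O(\sqrt n).
\]
Minimize over real $t'\in[0,t]$, at a rounding cost of $O(1)$, and exchange the minimum with the supremum. The result is the hypothesis of Lemma \ref{lem:sp} with $\nu=\min\{\bmu,\lambda\}$. Thus $F\le F_\lambda$, and we let $\lambda$ decrease to $B$.
\end{proof}

\section{The Optimal Trade Off}\label{sec:exact}
\subsection{Equidistant Channels}
\begin{theorem}\label{thm:equi}
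Let $W$ be equidistant. Put $s_*=\frac13$ if $|\X|=2$ and $s_*=\frac12$ otherwise. Then for all $R>0$ and $T\ge0$,
\[
F(R,T)=\sup_{\rho\ge0,\ 0<s\le s_*}\big[\min\{E_0(\rho),\mu(s)\}-\rho R-sT\big].
\]
Through (\ref{eq:EF}) this determines $\E(R,\Ex)$. In particular $\E(R)=\sup_{\rho\ge0}[\min\{E_0(\rho),\mu(s_*)\}-\rho R]$.
\end{theorem}
\begin{proof}
Here $\mu$ is concave and symmetric, so the right side is $F_A$ with $A=\mu(s_*)$. This $A$ is admissible, and $B\le A$. Apply Theorems \ref{thm:inner} and \ref{thm:outer}.
\end{proof}

\begin{corollary}
The formulas (\ref{eq:bsc}) hold for the BSC with $0<p<\frac12$.
\end{corollary}
\begin{proof}
The function $E_0$ increases from $0$ to $\mu(\frac12)$, so $\rho_s$ exists for $s\le\frac13$. If $E_0(\rho)$ and $\mu(s)$ differ, lowering the parameter of the larger one does not decrease the bracket. Hence $F(R,T)=\sup_{0<s\le1/3}[\mu(s)-\rho_sR-sT]$. Now use (\ref{eq:EF}).
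\end{proof}

Thus the BSC attains the sphere packing exponent exactly when $R\ge E_0'(\rho_{1/3})$. At lower rates its exponent is the tangent line $\mu(\frac13)-\rho_{1/3}R$.

\subsection{General Channels}
\begin{theorem}\label{thm:gen}
The bounds also meet in the following cases.
\begin{enumerate}
\item[(a)] If $|\X|=2$ and $\bmu(\frac13)=\mu(\frac13)\le\mu(\frac12)$, then $F=F_{\mu(1/3)}$ for all $R$ and $T$.
\item[(b)] Suppose $\min\{\mu,E_0(1)\}$ is nondecreasing on $(0,\frac12]$, as it is for all binary input channels and all pairwise reversible channels. If $E_r(R)=E_{sp}(R)$, then $F(R,T)=F_\infty(R,T)$ for all $T$.
\item[(c)] If $W$ has no zero entry and $R<C$, then (\ref{eq:EF}) holds with $F_\infty$ in place of $F$ for all sufficiently small $\Ex>0$.
\item[(d)] If $W$ has no zero entry and $\mu$ is concave, then $\lim_{R\downarrow0}F(R,T)=\sup_{0<s\le1/2}[\min\{\mu(s),B\}-sT]$.
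\end{enumerate}
\end{theorem}
\begin{proof}
(a) With two inputs $d=\mu(\frac12)$. So $\mu(\frac13)$ is admissible, and it is at least $B$.

(b) Binary input channels satisfy the hypothesis because $E_0(1)\le\mu(\frac12)=d$. In general $A=E_0(1)$ is admissible, and some $\rho^*\le1$ attains $E_{sp}(R)$. If $\min\{E_0(\rho),\bmu(s)\}>A$, then replacing $\rho$ by $\rho^*$ gives a term of $F_A$ that is at least the original term of $F_\infty$. So $F_A=F_\infty$.

(c) The number $A=\min\{E_0(1),d\}$ is admissible. Let $D$ be the largest divergence between two rows of $W$. Then $\mu(s)/s\to D$ as $s\downarrow0$. By strict concavity $\mu(s)<Ds$ for $s>0$, and hence also $\bmu(s)<Ds$. Let $s_A$ be the least $s$ with $\bmu(s)=A$, and put $T_A=(1-R/C)A/s_A$. Thus $T_A<(1-R/C)D$.

Consider a term of $F_\infty$ with $\lambda=\min\{E_0(\rho),\bmu(s)\}>A$. It has $\rho\ge\lambda/C$ and $s\ge\lambda s_A/A$, so it is nonpositive when $T\ge T_A$. Therefore $F=F_A=F_\infty$ for $T\ge T_A$. Taking $\rho=\lambda/C$ and $s=\lambda/D$ with small $\lambda$ shows that $F_\infty(R,T_A)>0$. The claim follows for $0<\Ex\le F_\infty(R,T_A)$.

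(d) The upper bound is Theorem \ref{thm:outer}. For the lower bound take $\Delta=\Delta_0$, so that $\tW=W$. Assignment (i) shows that $h(\xi)\ge\mu(\xi_{(1)})$, so here $B=\inf h$. If a profile has a heavy entry above $\frac12$, then $Z\le e^{-\mu(s)}$ by (i). Otherwise split $\xi_0$ into two equal entries, and take the inputs attaining $h$ for the resulting vector. Let $P$ be uniform on the inputs $x,x'$ of the two halves. Since $\cosh v\le e^{v^2/2}$, we have $W_P(y)\le\sqrt{W(y|x)W(y|x')}\,e^{\sigma\Delta^2/8}$. Hence $\Lambda(\rho,s)\ge\min\{\mu(s),B\}-\sigma\Delta^2/8$. In Theorem \ref{thm:ach} let $R\downarrow0$ and then $\rho\to\infty$.
\end{proof}

\subsection{A Channel on Which the Straight Line Bound Is Not Tight}
The results above suggest that every DMC might satisfy $F=F_A$, with $A=\E(0^+)$ its zero rate exponent. At $T=0$ this would say that the straight line bound is always tight. This is false, even for symmetric channels.

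\begin{theorem}\label{thm:counter}
There is an additive noise channel for which no constant $A$ satisfies $\E(R)=F_A(R,0)$ at all rates.
\end{theorem}
\begin{proof}
In this proof rates and exponents are in bits. Let $q=2^{16}$, $\epsilon=2^{-320}$ and $\X=\Y=\mathbb Z_q$. A transition from $x$ to $y$ has \emph{cost} $0$ if $y=x$, cost $3$ if $y=x+q/2$, and cost $1$ otherwise. A transition of cost $j>0$ has probability $\epsilon^j$. The transition of cost $0$ then has probability at least $\frac12$.

The inputs $0$ and $q/2$ form a binary input symmetric channel with $\mu(\frac13)\ge-\log_2(q\epsilon)=304$. The function $E_0$ of that channel tends to its $\mu(\frac12)$ as $\rho\to\infty$. So Theorem \ref{thm:equi} gives $\E(0^+)\ge304$. A constant $A$ that works at all rates must therefore be at least $304$.

At $\rho=19$ we have $\epsilon^\sigma=1/q$, and the uniform input distribution on $\mathbb Z_q$ gives $E_0(19)\ge-\log_2\big(q(2/q)^{20}\big)=284$. Hence $F_A(2,0)\ge284-38=246$. We show that $\E(2)\le242$.

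Let $n=4k$. By passing to the best subcode it suffices to consider deterministic codes with $M=2^n+2$. Single out a message $m_0$ and let $S$ consist of all the others. We construct an output sequence. At each time let $x$ be the input of $m_0$.
\begin{itemize}
\item If at least half of $S$ is assigned $x+q/2$, output $x+q/2$ and keep only those members of $S$. They pay nothing and $m_0$ pays $3$.
\item Otherwise output $x$ and keep only the members of $S$ not assigned $x+q/2$. They pay at most $1$ and $m_0$ pays nothing.
\end{itemize}
Each step keeps at least half of $S$, so at least two members survive. If the second case occurs fewer than $3k$ times, two survivors each pay less than $3k$ in total.

Otherwise, after its $3k$th occurrence, pick a member of $S$ and output its input from then on. That member pays at most $3k$ in total. So does $m_0$, which pays nothing in $3k$ steps and at most $3$ in each of the other $k$.

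Either way two messages have likelihood at least $2^{-n}\epsilon^{3k}$ at the same output sequence. Thus $\Pe\ge2^{-n}\epsilon^{3k}/M$, and $\E(2)\le1+240+1$.
\end{proof}

\section{Erasure Exponent of Error Free Codes}\label{sec:free}
Let $\E_{\mathbf x}(R)$ be the best erasure exponent of codes with rate at least $R$ and $\Pe=0$. Put $\mu_*=\inf_{0<s<1}\mu(s)$. Nakibo\u{g}lu and Zheng \cite[Lemmas 5 and 6]{NZ} proved that the zero rate value is at most $\mu_*$. The next theorem gives the exact value at every positive rate, with no symmetry or concavity assumption.

\begin{theorem}\label{thm:free}
For every DMC whose zero error capacity is zero and every $R>0$,
\[
\E_{\mathbf x}(R)=\sup_{\rho\ge0}\big[\min\{E_0(\rho),\mu_*\}-\rho R\big].
\]
\end{theorem}
\begin{proof}
Fix $T>R+\Delta_0$ and let $M=\lceil e^{nR}\rceil$. A deterministic code with $\Pe>0$ has $\Pe\ge e^{-n\Delta_0}/M$, so its risk exceeds one for large $n$. Always erasing has risk one. Hence the code attaining $J_\tau(M,n)$ is error free and has $\Px=J_\tau(M,n)$. Theorem \ref{thm:ach} and Lemma \ref{lem:eval}(a) show that its erasure exponent is at least $\min\{E_0(\rho),\mu_*\}-\rho R-sT$ for all $\rho$ and $s$. Let $s\downarrow0$.

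For the converse, note that $\E_{\mathbf x}(R)\le F(R,T)$. Consider a two message code of length $t\le n$ and an output sequence at which both likelihoods are positive. Then $\tau W(y^t|m)\ge1$ for both messages. So every decision costs at least $\frac12W(y^t|1)^{1-s}W(y^t|2)^s$, for each $s\in(0,1)$. Summing letter by letter gives $J_\tau(2,t)\ge\frac12e^{-t\mu(s)}$, and hence $J_\tau(2,t)\ge\frac12e^{-t\mu_*}$. Apply Lemma \ref{lem:sp} with $K=2$ and $\nu\equiv\mu_*$.
\end{proof}

\section{Discussion}\label{sec:disc}
On equidistant channels the trade off has a simple description. Choose a level $\lambda$. Identifying the message costs $\rho$ per unit of rate, where $E_0(\rho)=\lambda$. Confirming it costs $s$ per unit of threshold, where $\mu(s)=\lambda$. With two inputs the level is capped at $\mu(\frac13)$, because three equally likely messages cannot be split evenly. Unlike the two phase code of \cite{NZ}, the encoder here never commits to a tentative decision, and it resumes the search whenever the leader loses its advantage. It works with all $M$ weights, and we make no claim about its complexity.

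We have not determined the trade off for all DMCs. Two gaps remain.

The first is at low rates and large erasure exponents, for channels not covered by Theorem \ref{thm:equi} or Theorem \ref{thm:gen}(a). Theorem \ref{thm:counter} shows that no formula of the form (\ref{eq:FA}) can fill it in general. In that example a leader competes with a large set of messages, and the inputs that best separate the leader from the set are not those that best split the set. The quantity $\Lambda$ in Theorem \ref{thm:ach} accounts for such conflicts, but we do not know whether that theorem is tight for them.

The second gap is above the critical rate, for channels that violate the monotonicity condition of Theorem \ref{thm:gen}(b). Local minima of $\mu$ do affect the answer: Theorem \ref{thm:free} depends on $\inf\mu$, whereas $F_\infty$ depends only on $\bmu$. For such channels we have exact results at small erasure exponents only.

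\appendix[Proof of Lemma \ref{lem:two}]
The case $t=0$ is trivial. For $t\ge1$ put $\eta=\frac1t\ln(v_2/v_1)$ and $\beta=\sup_s[\mu(s)-s\eta]$. Write $W_x$ for $W(\cdot|x)$. For each pair $(x,x')$, let $V$ range over the distributions on the outputs that the two inputs share. By the minimax theorem,
\[
\min_V\max\{D(V\|W_x),\,D(V\|W_{x'})-\eta\}=\sup_{0<s<1}[\mu_{xx'}(s)-s\eta]\le\beta .
\]
Generate $Y^t$ by using at each time the minimizing $V$ for the current pair of inputs, and call the resulting law $V$ as well. Let $L_m=\ln\big(V(Y^t)/W(Y^t|m)\big)$. Then there are martingales $N_1$ and $N_2$ with
\[
L_1\le t\beta+N_1,\qquad L_2\le t(\beta+\eta)+N_2 .
\]
The conditional variances of their increments are bounded by a constant depending only on $W$, because $\sum_yV(y)\ln^2V(y)$ is bounded on the simplex. So $\mathbf E|N_m|=O(\sqrt t)$. By Jensen's inequality,
\[
\ln\sum_{y^t}\min_m v_mW(y^t|m)\ge\mathbf E\min_m\{\ln v_m-L_m\}\ge\ln v_1-t\beta-O(\sqrt t).
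\]
Finally $v_1e^{-t\beta}=\inf_sv_1^{1-s}v_2^se^{-t\mu(s)}$. \hfill$\square$

\end{document}
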